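\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\chn}{\mathbf{CH}^n}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Complex hyperbolic mirror complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

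\begin{abstract}
We remove from a complete finite volume complex hyperbolic manifold a compact union of totally geodesic complex hypersurfaces whose branches meet like the mirrors of finite unitary reflection groups. We prove that the complement carries a complete finite volume $A$-regular metric of negative sectional curvature. The branches need not be disjoint, orthogonal, or far apart. The same conclusion holds for the projectivized mirror complement of every irreducible finite unitary reflection group of rank at least two. In particular, all these manifolds are aspherical.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complete finite volume complex hyperbolic $n$-manifold. An {\it arrangement} in $M$ is a subset $S$ whose preimage in $\chn$ is the union of a locally finite family of complex hyperplanes. We say that $S$ has {\it reflection type} if, at every point of $\chn$, the tangent spaces of the hyperplanes through that point form the full set of mirrors of a finite unitary reflection group.

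For compact $S$ with pairwise disjoint hyperplanes, Belegradek \cite[Theorem 1.1(iii)]{Bel} found a complete finite volume metric of $\sec<0$ on $M\setminus S$ which is {\it $A$-regular}, meaning that the curvature tensor and each of its covariant derivatives are bounded. Our main result lets the hyperplanes cross.

\begin{thm}\label{thm: main}
If $S$ is a compact arrangement of reflection type in a complete finite volume complex hyperbolic manifold $M$, then $M\setminus S$ admits a complete finite volume $A$-regular metric of $\sec<0$. The metric can be chosen complex hyperbolic outside any given neighborhood of $S$.
\end{thm}

The theorem covers orthogonal crossings. It also applies to the mirrors of all complex reflections in any cocompact lattice of $PU(n,1)$, with $M$ the quotient by a torsion-free subgroup of finite index. Every finite reflection group $W\subset U(n)$ lies in such a lattice. To see this, realize $W$ over a large cyclotomic field, and add to an invariant totally positive Hermitian form a form of rank one that is negative at just the given place.

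The proof applies to certain complex hyperbolic cone manifolds as well, and gives the following.

\begin{thm}\label{thm: proj}
If $W\subset U(V)$ is an irreducible finite reflection group and $\dim V\ge 2$, then the complement of its mirrors in $\mathbb P(V)$ admits a complete finite volume $A$-regular metric of $\sec<0$.
\end{thm}

This strengthens the asphericity of mirror complements, due to Deligne \cite{Del} for Coxeter groups and completed by Bessis \cite{Bes}. Theorem~\ref{thm: main} has the following consequences.

\begin{cor}\label{cor: main}
If $M$ and $S$ are as in Theorem~\ref{thm: main}, then\newline
\textup{(1)} $M\setminus S$ is aspherical;\newline
\textup{(2)} $\pi_1(M\setminus S)$ satisfies the Borel conjecture in the form of \cite[Addendum 0.5]{FJ};\newline
\textup{(3)} $\pi_1(M\setminus S)$ is acylindrically hyperbolic.
\end{cor}

Earlier work concerns disjoint or orthogonal hyperplanes. In real hyperbolic manifolds, negatively curved metrics on the complement were built by Fujiwara \cite{Fuj} in the disjoint case and by Abresch-Schroeder \cite{AS} in the orthogonal case. Minemyer \cite{Min} drilled totally real surfaces in complex hyperbolic surfaces, and Cho-Lafont-Miller-Minemyer \cite{CLMM} treated products of hyperbolic manifolds. For orthogonal arrangements, Allcock \cite{All00} proved asphericity, and Belegradek-Hruska \cite{BH} proved relative hyperbolicity under a sparseness assumption. For crossings of Coxeter type, Allcock \cite{All13} deduced asphericity from a conjectural CAT(0) inequality. See \cite{PP} for recent work on that conjecture, and \cite{OAI} for the related $K(\pi,1)$ conjecture for Artin groups. We use neither conjecture.

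Some condition on the crossings is necessary. The complement of a tangent arrangement is a homotopy retract of a cover of $M\setminus S$, and it need not be aspherical.

The other two parts of \cite[Theorem 1.1]{Bel}, a finite volume metric of $\sec\le-1$ and relative hyperbolicity, do not extend to our setting. By \cite{DM}, a finite cover of the moduli space of five points on the sphere has the form $M\setminus S$, and commuting Dehn twists rule out both properties for it \cite{BF,AAS}.

As in \cite{Bel}, we need $S$ to be compact. We leave the following open.

\begin{quest}
Does the conclusion of Theorem~\ref{thm: main} hold if $S$ enters the cusps of $M$, and the metric may be changed in the cusps?
\end{quest}

Our method would require deforming the flat base of a cusp cross-section to a cone manifold of negative curvature, and we have no such deformation in general.

\section{Outline of the construction}

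Transversally to a stratum of $S$, the metric is close to a flat cone $dr^2+r^2\s$. To open a cusp we must first turn the link $\s$ into a thin circle bundle over a negatively curved base. We do so very slowly as $r$ decreases, a device used for instance in \cite{CN,Ont}. The curvature stays almost nonpositive provided the links have $\sec\le1$ and {\it shrink} along the deformation.

Links with $\sec\le 1$ come from the Dunkl connections of Couwenberg-Heckman-Looijenga \cite{CHL}, reviewed in Section~\ref{sec: dunkl}. The key point, proved in Section~\ref{sec: monotone}, is that they shrink under a suitable identification. The argument uses the heat equation and is modelled on Hamilton's Harnack inequality \cite{Ham}.

The remaining positive curvature is measured against the Hessian of an auxiliary convex function. We work in the Lorentzian cone over $M$, and at the very end pass to a spacelike level set of that function, where the Gauss equation absorbs the errors. The function grows like the power $5/4$ of the distance to each stratum. This makes its Hessian large enough to dominate the errors caused by varying cone angles.

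Section~\ref{sec: tensors} sets up these estimates, using Thom-Mather control data and the nested coordinates of \cite{DCP}. Sections~\ref{sec: path} and~\ref{sec: end} build the model for one stratum. Section~\ref{sec: drill} removes all strata, deepest first.

{\bf Convention.} We write $\Rm(X,Y)=\langle R(X,Y)Y,X\rangle$ in any signature, and $(A\wedge A)(X,Y)=A(X,X)A(Y,Y)-A(X,Y)^2$ for a symmetric form $A$. On nonnegative forms, $A\mapsto A\wedge A$ is monotone and superadditive. If $A>0$, then $|\cdot|_A$ is the norm on tensors defined by $A$. A curvature tensor of $A$-norm at most $c$ lies between $-cA\wedge A$ and $cA\wedge A$.

\section{Dunkl cones and their links}\label{sec: dunkl}

A {\it type} of {\it rank} $k$ is a $k$-dimensional Hermitian space $V$ with the set $\cH$ of mirrors of an irreducible finite reflection group $W$. Let $V^\circ$ be the mirror complement and $N_V$ the group of unitary symmetries of $\cH$. The identity component of $N_V$ is the circle of scalars, whose generator we call $\xi$.

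Let $\ell_H$ be a linear equation of $H\in\cH$, and $\pi_H$ the orthogonal projection to $H^\perp$. By Schur's lemma $\sum\pi_H=c_V\,\mathrm{id}$, where $c_V=|\cH|/k$. The stabilizer $W_p$ of $p\in V$ is a reflection group, so it gives an orthogonal splitting
\begin{equation}\label{form: split}
V=L\times V_1\times\dots\times V_l
\end{equation}
into its fixed space and types $V_i$. If $p\ne0$, then $c_{V_i}<c_V$, because by irreducibility some mirror missing $p$ does not contain $V_i$.

For $\ka\ge0$ set
\[
\nabla=d-\ka\sum_{H\in\cH}\frac{d\ell_H}{\ell_H}\,\pi_H,\qquad a=1-\ka c_V .
\]
The holomorphic Euler field $E$ satisfies $\nabla E=a\,\mathrm{id}$. We quote the following from \cite[Sections 2--3]{CHL}.

\begin{thm}\label{thm: chl}
The connection $\nabla$ on $TV^\circ$ is flat and torsion-free. If $k\ge2$, there is a $W$-invariant parallel Hermitian form $h$, smooth in $\ka$, which is the given form for $\ka=0$, is positive definite for $a>0$, and is semidefinite with kernel $\C E$ for $a=0$.
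\end{thm}

For $k=1$ we take $h=a|z|^{2a-2}|dz|^2$, and what follows is elementary. We only use values of $\ka$ up to slightly beyond $1/c_V$, so that $\ka c_{V_i}<1$ for all $p\ne0$. By Lemma~\ref{lem: product}, each $p\neq 0$ then has a {\it product chart} $(y,x_1,\dots,x_l)$. In it, $\nabla$ is the product of the standard connection of $L$ and the connections of the $V_i$ with the same $\ka$. Objects attached to $V_i$ carry the subscript $i$.

For $0<\ka<1$ every parallel endomorphism of $TV^\circ$ is scalar. Indeed, it commutes with the monodromy about each mirror, so it extends holomorphically across generic mirror points, and hence over $V$. It is $E$-invariant, hence constant, and so it commutes with every $\pi_H$.

Thus a nondegenerate $h$ is unique up to a factor, and is $N_V$-invariant. Moreover, the holonomy of $V_i$ fixes no nonzero vector. So the factors of a product chart are $h$-orthogonal, and $h$ restricts to a multiple of $h_i$ on $V_i$. For $\ka=0$ this follows by continuity.

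Since $h(E,E)$ vanishes for $a=0$, the function $\Phi=h(E,E)/a$ is smooth in $\ka$. It satisfies
\[
\p\Phi=h(\cdot,E),\qquad \p\bar\p\Phi=ah,\qquad \Phi(tz)=|t|^{2a}\Phi(z).
\]
For $a=0$ it is a nonnegative constant. Were this constant zero, $\lim\Phi/a$ would be a nonconstant plurisubharmonic function on $\mathbb P(V^\circ)$, bounded in product charts, which is impossible. So we normalize $h$ to have $\Phi=1$ for $a=0$. Then $Q=(\Phi-1)/a$ is smooth in $\ka$, and $EQ=\Phi>0$.

For $a>0$ the {\it Dunkl cone} is $V$ with the flat metric $ah$. Its position field is $w=E/a$, and $|w|^2=\Phi$. It is a polyhedral cone with cone angles $2\pi(1-\ka)$ along the mirrors \cite{dBP}.

In a product chart $E=E_L(y)+a\sum w_i$. After rescaling the $x_i$ we get, also for $a\le0$,
\begin{equation}\label{form: Q}
h=h_L+\sum a_ih_i,\qquad Q=Q_L(y)+\sum\Phi_i(x_i).
\end{equation}
Two such charts at the same point differ by a change of $y$ and a unitary symmetry of the arrangement in $\prod V_i$. This is because the transition map preserves the factors, their position fields, and their metrics.

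On the {\it link} $\{Q=0\}$ put $\theta=\im\p Q$ and $\bk=\re h-a\theta^2$. Then $\theta(\xi)=1$ and $\bk(\xi,\cdot)=0$. For $a\ne0$ the link is locally the quadric $h(w,w)=1/a$ in a flat Hermitian space. Hence $\bk$ is a K\"ahler metric of constant holomorphic curvature $4a$ on $\mathbb P(V^\circ)$, with K\"ahler form $\frac12d\theta$. Positivity of $\bk$ for small negative $a$ follows from (\ref{form: Q}) by compactness. Consider the metrics
\begin{equation}\label{form: sigma}
\s=\alpha\bk+b^2\theta^2,\qquad \alpha,b>0 .
\end{equation}
By O'Neill's formulas, a horizontal plane of K\"ahler angle $\vartheta$ has curvature
\[
\frac a\alpha(1+3\cos^2\vartheta)-\frac{3b^2}{\alpha^2}\cos^2\vartheta ,
\]
a plane containing $\xi$ has curvature $b^2/\alpha^2$, and components with exactly one vertical entry vanish. So $\sec(\s)\le1$ if $b=\alpha\ge a$, and also if $b\le\alpha$ and $a<0$. The case $\alpha=b=a$ is the unit sphere of the Dunkl cone.

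\section{The links shrink}\label{sec: monotone}

In this section $a>0$, and derivatives are taken in flat unitary coordinates $w^j$ of the Dunkl cone, with $\Phi=\sum|w^j|^2$. Let $\varphi=-\p_\ka\Phi$ and $c=c_V/a$. Homogeneity of $\Phi$ gives
\begin{equation}\label{form: homog}
\varphi(zw)=|z|^2\left(\varphi(w)+c\,|w|^2\log|z|^2\right).
\end{equation}
Lift $\p_\ka$ to the family of cones by
\begin{equation}\label{form: T}
T=\p_\ka+\tfrac12\left(\bar\p_1\varphi,\dots,\bar\p_k\varphi\right)-\tfrac12c\,w .
\end{equation}
By (\ref{form: homog}), $T\Phi=0$ and $T$ commutes with $w$. The $\ka$-derivative of the metric is $-\p\bar\p\varphi$, so its derivative along $T$ is the form $X\mapsto\re\p_X\p_X\varphi-c|X|^2$.

Near $p\neq0$, adjust the product chart so that $\Phi=|y|^2+\sum\Phi_i$. The $\ka$-derivative of the chart is a $W_p$-invariant holomorphic vector field $\zeta$, and
\begin{equation}\label{form: local phi}
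\varphi=\sum\varphi_i+\varphi',\qquad \varphi'=-2\re\langle\zeta,w\rangle .
\end{equation}
The tensors $\zeta$, $\nabla\zeta$, $\nabla^2\zeta$ are bounded near $p$. Indeed, at a generic point of a mirror $\{w^1=0\}$ with stabilizer of order $d$, the field $\zeta$ is a combination of the $\p_y$ and $w^1\p_1$. Its coefficients are holomorphic in $y$ and $(w^1)^{d/(1-\ka)}$, and $d/(1-\ka)\ge2$. The norms of the three tensors are plurisubharmonic, so they also stay bounded near sets of complex codimension two.

\begin{prop}\label{prop: monotone}
$|\p_X\p_X\varphi|\le c|X|^2$ for all $X$. Hence the flow of $T$ does not increase the metric of the unit sphere.
\end{prop}

\begin{proof}
Let $\Delta=\sum\p_j\bar\p_j$, let $\varphi^t=e^{t\Delta}\varphi$ be the heat flow (see Appendix~\ref{sec: heat}), and set $R^t=\p\p\bar\p\bar\p\varphi^t$. By (\ref{form: homog}),
\begin{equation}\label{form: selfsim}
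\varphi^t(w)=t\,\varphi^1(w/\sqrt t)+c\,(|w|^2+kt)\log t .
\end{equation}

{\bf Step 1.} We show by induction on $k$ that
\begin{equation}\label{form: cone}
|R^t(X,X,\bar Y,\bar Y)|\le R^t(X,Y,\bar X,\bar Y)\quad\text{for all }X,Y.
\end{equation}
If $k=1$, then $\varphi$ is radial and its heat flow is the same as in the plane. So $\Delta^2\varphi^t$ is a positive multiple of the heat kernel, and (\ref{form: cone}) holds.

Let $k\ge2$. The tensors satisfying (\ref{form: cone}) form a closed convex unitarily invariant cone. Let $d^t$ be the distance from $R^t$ to this cone. It is a subsolution of the heat equation on $V^\circ$, and is locally bounded by Lemma~\ref{lem: heat}. Hence it is a weak subsolution on $V$.

Near $p\ne0$ consider
\[
\varphi^t-\sum\varphi_i^t-\varphi'-t\Delta\varphi' .
\]
Since $\p\p\bar\p\bar\p\varphi'=0$, this is a bounded $W_p$-invariant solution with zero initial value. Extend it by zero to $t<0$. Lemma~\ref{lem: heat} then gives $R^t=\sum R_i^t+O(t^N)$ near $p$, for every $N$. By induction, $d^t=O(t^N)$ on the unit sphere.

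By (\ref{form: selfsim}) we have $d^t(w)=t^{-1}d^1(w/\sqrt t)$. So $d^t$ decays faster than any power at infinity, and $\int d^t=t^{k-1}\int d^1$. The integral of a rapidly decaying subsolution cannot increase. Therefore $d^1=0$.

{\bf Step 2.} Fix a point $w\in V^\circ$ and a vector $X$. As $\varphi^1$ is rotation invariant, there are functions $u,v$ of $s=\log|z|^2$ with
\[
\p_X\bar\p_X\varphi^1(zw)=u(s),\qquad \p_X\p_X\varphi^1(zw)=\frac{\bar z}{z}\,v(s).
\]
Inequality (\ref{form: cone}) with $Y=w$ reads $|(v+v')'|\le u''$.

The quantities $u'/z$ and $(v+v')/z$ are components of $\p\p\bar\p\varphi^1$, which is bounded near the vertex by Lemma~\ref{lem: heat}. So $u'$ and $v+v'$ tend to $0$ as $s\to-\infty$. On $V^\circ$ the function $\varphi^t$ is smooth up to $t=0$. Thus (\ref{form: selfsim}) with $t=e^{-s}$ gives $u'\to c|X|^2$ and $v+v'\to\p_X\p_X\varphi(w)$ as $s\to\infty$. Integrating over $s$ finishes the proof.
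\end{proof}

\section{Tensors near an arrangement}\label{sec: tensors}

{\bf Arranged manifolds.} Consider products $Y\times V_1\times\dots\times V_l$, where $Y$ is open in a Euclidean space and the $V_i$ are types. Near $Y\times0$ we call the following objects {\it controlled}:
\begin{itemize}
\item functions and covariant tensors pulled back from $Y$;
\item vector fields $U(y)+\sum c_i(y)\xi_i$ with $U$ tangent to $Y$;
\item diffeomorphisms $(y,x)\mapsto(\phi(y),n(y)x)$, where $n(y)$ is unitary and preserves the arrangement.
\end{itemize}
An {\it arranged manifold} is a pair $(X,S)$ in which every point is the center $(y,0)$ of a chart in such a product, with $S$ corresponding to the mirrors. By (\ref{form: split}) a chart induces charts centered at nearby points. We require any two charts with the same center, induced ones included, to differ by a controlled map. An object on $X$ is controlled if it is controlled near the center of each chart.

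A {\it connection} on $X$ assigns $1$-forms $\cA_i$ on $Y$ to each chart. The equations $dx_i+\cA_i\xi_i=0$ must not depend on the chart, and in induced charts near the center every factor inside $V_i$ must get the form $\cA_i$.

Controlled partitions of unity exist, and each type carries a positive $N_V$-invariant function $r$ on $V\setminus0$ that is controlled and homogeneous of degree one. These two facts follow together by induction on the rank, using products of cutoff functions of $y$ and the $r_i$. In particular, connections exist. Fix $r$ for each type, and let $\Sigma=\{r=1\}$.

The cone $(0,\infty)\times B$ over an arranged manifold $B$ is arranged by the charts $(r,y,rx)$. In this sense $V\setminus0$ is the cone over $\Sigma$. Quotients by the circle of scalars are arranged by taking slices in the variable $y$.

{\bf Nested coordinates.} The space $V\setminus0$ is covered by finitely many sets $\{|x_i|<c|y|\}$ in splittings (\ref{form: split}), with $y$ in a narrow cone in $L$. Apply this to each factor of a chart, then to each new factor, and so on. Locally this covers $X\setminus S$ by finitely many regions. Each has the variable $y$ and vector variables $y_P$, indexed by the vertices of a forest.

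The {\it top} vertices correspond to the factors $V_i$. A vertex is {\it under} $P$ if it is $P$ or a descendant of $P$. The variables under $P$ span a type $V_P$. Put
\[
\rho_P=|y_P|,\qquad \mu_P=\rho_P^2/\rho_{P^+}^2,
\]
where $P^+$ is the parent of $P$, and $\rho_{P^+}=1$ if $P$ is a top vertex.

As coordinates $z^j$ we use $y$, the $\log\rho_P$, and angular coordinates of the $y_P$. Write $\rho(j)=\rho_P$ if $z^j$ belongs to $y_P$, and $\rho(j)=1$ if it belongs to $y$. The Euclidean metric of the chart is comparable to $\sum\rho(j)^2(dz^j)^2$. Set
\[
A_*=\sum\rho(j)^{5/4}(dz^j)^2 .
\]
This form is well defined up to bounded factors over compact subsets of $X$. All bounds in this section are meant over compact subsets, off $S$. A symmetric form is {\it dominant} if it is at least a positive constant times $A_*$.

A function is {\it b-smooth} if it is smooth in $y$, the angular coordinates, and the $\mu_P\ge0$. A tensor or vector field is b-smooth if its components are. A diffeomorphism is b-smooth if, for it and its inverse, the new $y$, the new angles, and the changes of the $\log\rho_P$ are.

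A b-smooth object is {\it regular} if on each face $\mu_P=0$ it has the controlled form with respect to $V_P$, the variables not under $P$ playing the role of $y$. For a covariant tensor, this means that on the face it involves neither the variables under $P$ nor their differentials. Controlled objects are regular, and so are $|x_i|^2$ and $|dx_i|^2$.

A function is {\it creased} if it is locally a regular function plus terms $\rho_{P}^{5/4}f_P$. Here $f_P$ is b-smooth, and is regular on the face of each vertex that $P$ is not under. Regular vector fields generate regular diffeomorphisms, and these preserve regular tensors and creased functions. In families, the parameter counts as part of $y$.

\begin{lem}\label{lem: control}
Let $X$ be $V\setminus0$, or the cone over an arranged manifold whose arrangement is compact. If $\rho>0$ is regular and homogeneous of degree one, then $\rho=r\circ\phi$, where $\phi$ is isotopic to the identity through homogeneous regular diffeomorphisms. If $\rho$ is $N_V$-invariant, the isotopy can be chosen equivariant.
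\end{lem}

\begin{proof}
Let $\rho_s=(1-s)\rho+sr$. By homogeneity, in each chart some $y$-derivative of $\rho_s$ is nonzero. So the equation $U_s\rho_s=\rho-r$ has local regular solutions $U_s$. Patch them into a dilation invariant field, average over $N_V$ if needed, and integrate.
\end{proof}

{\bf Normal metrics.} Let $G$ be a regular metric comparable to the Euclidean one in charts. Its {\it leading metric} at $P$ is the part of $G|_{V_P}$ of first order in $\mu_P$.

In Section~\ref{sec: path} we identify each Dunkl cone with a homogeneous $N_V$-invariant metric $g_\ka$ on $V^\circ$, in such a way that $\Phi=|x|^2$ and $g_0$ is Euclidean. We call $G$ {\it normal} if each chart has smooth functions $\ka_i(y)\in[0,1/c_{V_i})$ such that the leading metric at every vertex in $V_i$ is $g_{\ka_i(y)}$. The metrics $g_\ka$ will themselves be normal. Their construction is by induction on the rank, so there is no circularity.

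Adding products of regular $1$-forms does not change leading metrics. Regular diffeomorphisms preserve normality when the $\ka_i$ are constant.

For a set $I$ of top vertices let $Y_I=\{x_i=0,\ i\in I\}$. The subscript $I$ refers to the restrictions of $G$ and of functions to $Y_I$. The subscript $i$ refers to the leading metric on $V_i$, the other variables being fixed. We pull all these tensors back by the projections of the chart.

\begin{lem}\label{lem: estimates}
Let $G$ be normal and $u$ creased. Take derivatives with respect to $G$, or with respect to $G-2d\tau^2$, where $\tau$ is controlled and $|d\tau|_G\ge0.9$.

\textup{(1)} Regular $2$-tensors and $du$ are bounded in the $G$-norm. Covariant derivatives of regular tensors are regular. Regular $3$-tensors and $\Hess u$ are bounded in the $A_*$-norm.

\textup{(2)} If $\rho=\max_{i\in I}\rho_i$, then in the $A_*$-norm
\begin{gather*}
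\Rm=\Rm_I+\sum_{i\in I}\Rm_i+O(\rho^{1/8}),\\
\Hess u=\Hess_Iu_I+\sum_{i\in I}\Hess_iu+O(\rho^{1/8}).
\end{gather*}

\textup{(3)} Part \textup{(2)} survives the following generalizations. The coefficients may depend on $\log\rho_j$, for top vertices $j$, as further independent variables, with all derivatives bounded. The leading metrics at $i\in I$ need not be flat. The function $u$ may contain terms $\rho_j^{-1/4}\rho_P^{5/4}f_P$, where $P$ is under the top vertex $j$ and $f_P$ depends only on $y$ and $x_j$. The constants depend only on bounds for derivatives of the coefficients, and for the ratio of $G$ to the Euclidean metric.
\end{lem}

\begin{proof}
A component of a regular tensor, or any coordinate derivative of it, is divisible by $\mu_P$ as soon as one of its indices is under $P$. Also, $\rho(j)^2$ is the product of the $\mu_P$ such that $j$ is under $P$. This gives the bound on $2$-tensors.

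It also shows that $\rho(q)^{-2}G_{qp}$ and $\rho(q)^{-2}\Gamma_{ij,q}$ are b-smooth. The first matrix has determinant bounded away from zero, in the Lorentzian case too. So the Christoffel symbols $\Gamma_{ij}^p$ are b-smooth. On the face $\mu_P=0$ the matrix is block triangular, which gives two facts on that face.
\begin{itemize}
\item If $p$ is not under $P$, then $\Gamma^p_{ij}$ vanishes when $i$ or $j$ is under $P$. Otherwise it is the symbol of the restricted metric.
\item If $i,j,p$ are under $P$, then $\Gamma^p_{ij}$ is the symbol of the leading metric.
\end{itemize}
Hence covariant derivatives of regular tensors are regular. The same holds for
\[
R_{ijkq}=\p_i\Gamma_{jk,q}-\p_j\Gamma_{ik,q}+\Gamma^p_{ik}\Gamma_{jq,p}-\Gamma^p_{jk}\Gamma_{iq,p}.
\]
If all four indices are under $P$, this component agrees modulo $\mu_P^2$ with the curvature of the leading metric.

Suppose a component has $n_P$ indices under $P$. Its $A_*$-norm is its size divided by $\prod\mu_P^{5n_P/16}$. So for a regular tensor, each $P$ with $1\le n_P\le3$ contributes a factor $O(\mu_P^{1/16})$. For $\Rm-\Rm_I-\sum\Rm_i$ this is also true when $n_P=4$, because those components are divisible by $\mu_P^2$. Its components with no index under any $i\in I$ vanish where all $\mu_i$, $i\in I$, do. This proves the first formula.

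The Hessian of $\rho_P^{5/4}f_P$ is $\rho_P^{5/4}$ times a b-smooth tensor. At vertices that $P$ is not under, it behaves as a regular tensor. Every other vertex $P'$ supplies a factor $\mu_{P'}^{5/8}$. If $n_{P'}\le1$, this leaves a factor $O(\mu_{P'}^{5/16})$ in the norm. If $n_{P'}=2$, the component agrees with the Hessian for the leading metric at $P'$, up to a term with one more factor $\mu_{P'}$. This proves the second formula and the bound on $\Hess u$. The same count bounds $du$.

None of this is affected by the changes in (3), where $\log\rho_j$ counts as a variable under $j$. The extra factor $\rho_j^{-1/4}=\mu_j^{-1/8}$ is absorbed by the gains $\mu_j^{5/16}$ and $\mu_j$ just found.
\end{proof}

An {\it $\eta$-crease} for $G$ is a creased function $\psi$ such that $|\psi|,|d\psi|\le\eta$ and $\Hess\psi+\eta G$ is dominant.

\begin{lem}\label{lem: crease}
Let $S$ be compact. Every compact smooth family of normal metrics has a smooth family of $1$-creases supported near $S$. Their multiples by $\eta$ are $\eta$-creases.
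\end{lem}

\begin{proof}
It suffices to find $u$ with $\Hess u+CG$ dominant for some $C$. By Lemma~\ref{lem: estimates}(1), such functions can be patched by a regular partition of unity. By induction on the rank and Lemma~\ref{lem: control}, the unit sphere of each $(V_i,g_\ka)$ has an $\eta$-crease $\psi_i$ with $\eta$ small. By (\ref{form: cone hess}), the function $|x_i|^{5/4}(1+\psi_i)$ has dominant Hessian on $V_i$. By Lemma~\ref{lem: estimates}(2), the sum of these functions works near the center of the chart.
\end{proof}

\section{A path of links}\label{sec: path}

{\bf Defining $g_\ka$.} Assume that for smaller ranks the identifications of Dunkl cones with $(V_i,g_\ka)$ have been made, and are regular in product charts.

Consider a smooth family of links (\ref{form: sigma}). In a product chart, identify the factors with $(V_i,g_\ka)$ and dilate each $x_i$ by $\sqrt\alpha$. Then drop one coordinate of $y$, which by (\ref{form: Q}) is a smooth function of the others and of $\sum|x_i|^2$. This gives charts on the total space of the family. Their transition maps are regular, by the remark after (\ref{form: Q}) and the induction hypothesis. In these charts $\s$ differs from the sum of the metrics $g_\ka$ of the factors by products of regular $1$-forms. So $\s$ is normal.

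Patching coordinate fields and averaging over $N_V$, we get a regular invariant lift of the parameter field. Fix such a lift $T^0$ of $\p_\ka$ for the family $\alpha=b=a>0$. Its flow identifies these links with the round sphere. Extending homogeneously gives $g_\ka$, with all the properties stated above.

\begin{prop}\label{prop: path}
Fix a type $V$ and $\ka_1<1/c_V$. For each small $\eta>0$ and all sufficiently small $b>0$ there are smooth $N_V$-invariant families of normal metrics $\s_s$ on $\Sigma$ and $\eta$-creases $\psi_s$, $s\in[0,3]$, with the following properties.

\textup{(1)} $\sec(\s_s)\le1$, \ $\p_s\s_s\le\eta(\Hess\psi_s+\s_s)$, \ and $|\p_s\psi_s|\le\eta$.

\textup{(2)} For $\ka\le\ka_1$ we have $g_\ka=\phi_\ka^*(dr^2+r^2\s_\ka)$. The family $\phi_\ka$ is isotopic to the identity through equivariant homogeneous regular diffeomorphisms. Up to a constant factor in $(0,1]$, the family $\psi_\ka\circ\phi_\ka$ is independent of $\eta$ and $b$.

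\textup{(3)} $\s_3=g_B+b^2\theta^2$, where $g_B$ is a normal metric of $\sec\le-1$ on $B=\Sigma/S^1$, and $\theta$ is a regular connection form. Moreover, $g_B$, $\theta$, $\psi_3$ are independent of $b$.
\end{prop}

\begin{proof}
In rank one we shrink a circle and take $\psi_s=0$. Assume $k\ge2$.

{\bf Step 1.} Choose a small $a_0>0$, and follow three consecutive paths in (\ref{form: sigma}), made stationary near the junctions:
\begin{itemize}
\item for $s\in[0,1]$, let $\alpha=b=a$ decrease from $1$ to $a_0$, with $\ka=s$ for $s\le\ka_1$;
\item for $s\in[1,2]$, keep $\alpha=b=a_0$, and let $a$ decrease to $-a_0$;
\item for $s\in[2,3]$, decrease only $b$, to its final value.
\end{itemize}
All these metrics have $\sec\le1$, and $g_B=a_0\bk$ has holomorphic curvature $-4$.

Trivialize the first path by $T^0$. Trivialize the second by a regular invariant lift chosen once for the family $\bk+\theta^2$ near $a=0$. It stays regular after the constant dilation by $\sqrt{a_0}$. Along this lift the $\ka$-derivatives of $\bk$ and $\theta$ are regular and annihilate $\xi$, so they are bounded in the $\bk$-norm. Hence $\p_s\s\le Ca_0\s$ on $[1,2]$, with $C$ independent of $a_0$. Fix $a_0$ with $Ca_0\le\eta/2$. On $[2,3]$ we have $\p_s\s\le0$. By Lemma~\ref{lem: control} we may transfer the whole family from the round sphere to $\Sigma$.

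Fix in advance invariant $1$-creases for $s\le\ka_1$. Extend a multiple of them over $[0,2]$ by Lemma~\ref{lem: crease}, and let $\psi_s$ be a small multiple of the result. Put $\psi_s=\psi_2$ for $s\ge2$. The Hessian of an invariant function is its Hessian on $B$ plus a mixed term of size at most $|d\psi|$. So the $\psi_s$ are $\eta$-creases for every $b\le a_0$.

It remains to correct the trivialization on $[0,1]$. The lift $T$ of (\ref{form: T}) shrinks the metric but need not be regular, so we approximate $U=T-T^0$ by regular fields.

{\bf Step 2.} We claim that near the center of any chart, $U=U_0+U_1$, where $U_0$ is regular, $\nabla U_1$ is bounded, and $U_1$ and its derivatives in the directions of $y$ are $O(|x|)$. We argue on the cone, by induction on the rank. By (\ref{form: T}) and (\ref{form: local phi}), $U$ is the sum of a regular field, the fields $T_i-T_i^0$ of the factors, and
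\[
U'=\tfrac12\Bigl(\zeta-(\nabla\zeta)^*w+\sum c_iw_i-cw\Bigr).
\]
The fields $T_i-T_i^0$ are homogeneous and independent of $y$. By induction they have bounded derivative.

The field $U'$ and all its $y$-derivatives are $W_p$-invariant and have bounded covariant derivative, by the bounds of Section~\ref{sec: monotone} applied to $\zeta$ and its $y$-derivatives. The holonomy of $V_i^\circ/W_i$ fixes no nonzero vector, so their components along $V_i$ are $O(|x|)$. Thus $U'(y,0)$ is a smooth field tangent to $Y$, and $U'-U'(y,0)$ has the properties required of $U_1$. Projecting to the unit sphere along the Euler field of $y$ proves the claim.

{\bf Step 3.} For fixed $\ka$, the field $U$ is a limit of regular fields in the norm $\sup|U|+\sup|\nabla U^\flat|_{A_*}$. We prove this locally, by induction on the codimension of the stratum. A regular partition of unity then gives the global statement.

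Let $\chi_\nu$ be a product of cutoff functions of the $r_i/\nu$, equal to $1$ near $x=0$. The field $(1-\chi_\nu)U_1$ is supported away from $Y$, so it is such a limit by induction. The form $\nabla(\chi_\nu U_1)^\flat$ is uniformly bounded, is supported where $|x|\le C\nu$, and has $yy$-components $O(\nu)$. Since $A_*\ge C^{-1}(dy^2+|x|^{-3/4}|dx|^2)$, the field $\chi_\nu U_1$ tends to zero as $\nu\to0$.

Now $\Hess\psi_s+\s_s$ is dominant. So Proposition~\ref{prop: monotone} yields, for each $\ka$, a regular lift along which the derivative of $\s$ is less than any prescribed positive multiple of this form. That condition is open in $\ka$ and convex in the lift. We may therefore patch these lifts in $\ka$ and average over $N_V$.

The new lift can be taken within distance $\sup|U|+1$ of $T^0$. So $|\p_s\psi_s|\le\eta$ if the multiple in Step~1 was small enough. Using the flow of the new lift on $[0,1]$ gives (1)--(3).
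\end{proof}

\section{The model end}\label{sec: end}

In this section $C$ denotes constants that depend only on the dimension and on the functions of one variable fixed below.

{\bf The Lorentzian cone.} Let $g_B$ be a normal metric of $\sec\le-1$ on $B$, let $\psi$ be an $\eta$-crease, and let $0<m\le1$. On the cone $Z$ over $B$ put
\[
G=dr^2+r^2g_B,\qquad \bG=G-2dr^2,\qquad u=mr\psi .
\]
For $\bG$ we have $\Rm=r^2(\Rm_B+g_B\wedge g_B)\le0$ and
\[
H_0:=\Hess(-\log r)=G/r^2,\qquad H_1:=\Hess u=mr(\Hess_B\psi-\psi g_B).
\]
Set $A=H_0+H_1$. For small $\eta$, the following hold on $\{\frac12\le r\le3\}$ with room to spare:
\begin{equation}\label{form: Z}
\begin{gathered}
H_1+10\eta H_0>0,\qquad H_1+\eta^{-1}H_0>0,\qquad \Rm\le\eta A\wedge A,\\
|u|,\ |du|_G,\ |du|_A,\ \bigl||dr|_G-1\bigr|\ \le\ 10\eta .
\end{gathered}
\end{equation}
The first two forms are even dominant. Their positivity implies that $H_0$ and $H_1$ lie between $-C\eta A$ and $2A$.

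{\bf The end.} Fix smooth functions of one variable as follows:
\begin{itemize}
\item $\chi$ vanishes on $(-\infty,1]$, equals $1$ on $[2,\infty)$, and has $0\le\chi'\le2$;
\item $f$ is convex, equals $\exp(e^t/4)$ for $t\le0$, and has $f'=1/\sqrt2$ for $t\ge1$;
\item $\omega$ has $\omega'=e^t/4$ for $t\le0$ and $\omega''>0$ for $t<3$, and equals $f$ for $t\ge3$;
\item $v$ is convex, is a positive multiple of $e^t$ near $-\infty$, and equals $f$ for $t\ge1$.
\end{itemize}
Take $B$, $g_B$, and $\psi=\psi_3$ from Proposition~\ref{prop: path}, so that $V\setminus0\to Z$ is a circle bundle. Change its connection form $\theta$ invariantly in $\{r<f(1)\}$ to make it controlled near $\{r\le f(0)\}$. Let $\Omega=d\theta$. On $V^\circ\times\mathbb R$ consider the Lorentzian metric $\bG+dt^2+b^2v(t)^2\theta^2$ and the functions
\[
\Psi=\log f(t)-\log r+\beta u,\qquad F=m\,\omega(t)+(1-\beta)u,\qquad\text{where }\beta=\chi(-t).
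\]
Let $\cE=\{\Psi=0\}$ with the induced metric, and let $A_\cE$ be the Hessian of $F|_\cE$. For $t\ge-1$ the hypersurface is $\{r=f(t)\}$. For $t\ge1$ its metric is $dr^2+r^2\s_3$.

Later $(Z,G,u)$ will be replaced by another manifold with a metric and functions $r,u$, over which the circle bundle is given. The same formulas then define the part $t\le0$ of $\cE$. Below, a dot denotes contraction by $\bG^{-1}$.

\begin{lem}\label{lem: end}
Suppose that \textup{(\ref{form: Z})} holds, and that $\Omega$, $\nabla\Omega$, $\Omega\cdot\Omega$, $\Omega\cdot dr$, $\Omega\cdot du$ have $A$-norm at most $\Lambda$. Let $\eta/m$ be small, and let $b$ be small in terms of $\eta$ and $\Lambda$. Then for $t\le0$ the hypersurface $\cE$ is uniformly spacelike, and
\[
A_\cE>0,\qquad \Rm_\cE\le C\eta m^{-2}A_\cE\wedge A_\cE,\qquad |F|,\ |dF|\le Cm .
\]
Moreover, $|\xi|$ and the $A_\cE$-norms of $dF$, $\xi^\flat$, $d\xi^\flat$ are bounded in terms of $m$ and $\Lambda$. For the cone $Z$ itself, all this holds for $t\le1$.
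\end{lem}

\begin{proof}
The ambient space is a twisted product (Appendix~\ref{sec: formulas}) whose fiber is the nonpositively curved cylinder $dt^2+b^2v^2\theta^2$. On this cylinder, for $t\le1$, the form $A_0=\Hess\omega$ is at least $e^t/C$ times the metric. So $|\xi|$ and the $A_0$-norms of $\xi^\flat$ and $d\xi^\flat$ are at most $Cb$.

Put $D=A+A_0$. For small $b$, the ambient curvature is at most $C\eta D\wedge D$, and the twisting changes $H_0$ and $H_1$ by at most $\eta D$. Along $\cE$,
\[
\langle d\Psi,d\Psi\rangle=(f'^2-1)/f^2+O(\eta)\in[-2,-\tfrac1{10}].
\]
We apply (\ref{form: gauss}), writing $\mu=-\langle dF,d\Psi\rangle/\langle d\Psi,d\Psi\rangle$.

Suppose $t\le-2$. Then $\Hess\Psi=D+O(\eta)D$, so $\Rm_\cE\le0$. Also $A_\cE=mA_0+\mu\Hess\Psi$, with $\mu\ge me^{2t}/C$.

Suppose $-2\le t\le0$. By (\ref{form: Z}), the terms containing derivatives of $\beta$ are $O(\eta)D$, and $m/C\le\mu\le Cm$. Hence
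\begin{gather*}
\Hess\Psi=H_0+\beta H_1+A_0+O(\eta)D,\\
A_\cE=mA_0+(1-\beta)H_1+\mu\Hess\Psi+O(\eta)D\ge mD/C .
\end{gather*}
Since $-C\eta D\le\Hess\Psi\le CD$, we get $\Rm_\cE\le C\eta D\wedge D$.

Suppose $0\le t\le1$ and the base is the cone $Z$. On $T\cE$ we have $dr=f'dt$. So there $\Hess\Psi=g_B+f^{-1}\Hess f+O(\eta)D$ and $H_0\le g_B+CA_0$. The same two conclusions follow.

In all cases $A_\cE\ge m(A_0+e^{2t}A)/C$. The remaining bounds follow, since $\xi^\flat=b^2v^2\theta$ and $v,v'\le Ce^t$.
\end{proof}

{\bf Joining the end to a Dunkl cone.} Choose small parameters $\delta$, $\eta$, $b$, $\e$ in this order, and set $m=\delta e^{-3}$ and $\lambda=e^{-3/\e}$. To {\it rescale} means to multiply lengths and the functions $r,u,F$ by $\lambda$. This preserves inequalities of the form $\Rm\le cA\wedge A$.

For $\ka\le\ka_1$ we define a metric $\tilde g_\ka$ and a function $F_\ka$ on $V^\circ\cap\{r>\lambda f(-1)\}$.
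\begin{itemize}
\item[(a)] For $r\ge\lambda f(3)$, put $s=\ka+(3-\ka)\chi(-\e\log r)$. Take the metric $dr^2+r^2\s_s$ and the function $\delta r^{1+\e}(1+\psi_s)$.
\item[(b)] For $r\le\lambda f(3)$, rescale the part $-1<t\le3$ of $\cE$, equipped with the function $F+m\chi(t)(r^{1+\e}-r)(1+\psi_3)$.
\item[(c)] These pieces fit smoothly. Pull the result back by a regular diffeomorphism that equals $\phi_\ka$ for $r\ge\e^5$ and is the identity when $r/\e^5$ is small. It is obtained by cutting off the isotopy of Proposition~\ref{prop: path}(2) and conjugating by a dilation.
\end{itemize}
Thus $\tilde g_\ka$ is normal and $N_V$-invariant, and equals $g_\ka$ for $r\ge\e^5$. The pair $\tilde g_\ka,F_\ka$ has the form allowed in Lemma~\ref{lem: estimates}(3), with bounds independent of $\e$.

\begin{prop}\label{prop: plug}
Let $\tilde A$ be the $\tilde g_\ka$-Hessian of $F_\ka$. There is $c_0>0$, independent of $\e$, such that for small $\e$
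\[
\tilde A\ge c_0\,\e\,r^{-1/4}A_*,\qquad \Rm\le C\eta\delta^{-2}\tilde A\wedge\tilde A,\qquad |dF_\ka|\le C\delta .
\]
\end{prop}

\begin{proof}
We may ignore (c). In region (a) let
\[
D=\e\,(d\log r)^2+\Hess\psi_s+\s_s ,
\]
and let a prime denote $r\p_r$. Then $-6\e\le s'\le0$ and $s''=O(\e^2)$.

Apply (\ref{form: cone curv}) and (\ref{form: cone hess}). By Lemma~\ref{lem: estimates}(1), the mixed terms are $O(\e)$ when link directions are measured by $\Hess\psi_s+\s_s$. So they are $O(\sqrt\e)$ in the $D$-norm. By Proposition~\ref{prop: path}(1) we have $-\s'\le6\e\eta(\Hess\psi_s+\s_s)$, $|\psi'|\le6\e\eta$, and $\Rm_\s\le\s\wedge\s$. Therefore
\[
\tilde A\ge\tfrac12\delta r^{1+\e}D,\qquad \Rm\le r^2\bigl(3\eta+O(\sqrt\e)\bigr)D\wedge D .
\]
As $r^\e\ge e^{-3}$, the claims follow. Here and below we only use $r\le1$.

In region (b) we work before rescaling. For $t\le1$ use Lemma~\ref{lem: end}, whose proof shows that $A_\cE$ is dominant there. For $t\ge1$ the metric is a cone with $\Rm\le0$, and
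\[
\Hess F=m\,\omega_{rr}\,dr^2+mr\bigl((\omega_r+\psi_3)\s_3+\Hess\psi_3\bigr).
\]
On $[1,2]$ this is dominant, and the added term changes it by $O(\e)$. On $[2,3]$ the added term contributes a positive multiple of $\e$ in the radial direction and $O(\e)$ in the other components. This suffices.
\end{proof}

\section{Construction of the metric and curvature estimates}\label{sec: drill}

A {\it datum} is an arranged manifold $X$ with a connection, a normal metric $G$, a creased function $u$, and a compact set $K$. We always work near $K$.

Let $\gamma,\tau$ be controlled functions, where $\tau=0$ or $|d\tau|_G\ge c'>0.9$. Put $\bG=G-2d\tau^2$ and $A=\Hess_\bG(\gamma+u)$. An {\it estimate} is a statement of one of the following kinds, with $c>0$:
\begin{itemize}
\item $A$ is dominant;
\item $A$ is dominant and $\Rm_\bG\le cA\wedge A$;
\item $A$ is dominant and $|du|_A\le c$;
\item $|u|\le c$, or $|du|_G\le c$, or $c'\le|d\gamma|_G\le c$.
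\end{itemize}
The bound on each $|d\tau|_G$ is always counted among the estimates.

\begin{rmk}\label{rmk: bounds}
Bounds on controlled $2$-forms can be expressed by estimates. Such a form $\Omega$ is a finite sum of terms $\gamma_0\,d\gamma_1\wedge d\gamma_2$ with controlled $\gamma_j$. A dominant $A$ stays dominant when $\gamma$ is replaced by $\gamma\pm\gamma_j/N$ or $\gamma\pm\gamma_j^2/N$, for large $N$. Mere positivity of these forms bounds $|\Hess\gamma_j|_A$ and $|d\gamma_j|_A$. Also, $\bG^{-1}$ is bounded in the $G$-norm. Together with estimates of the last kind, this bounds the $A$-norms of $\Omega$, $\nabla\Omega$, $\Omega\cdot\Omega'$, $\Omega\cdot d\gamma$, and $\Omega\cdot du$, for any two such forms $\Omega,\Omega'$.
\end{rmk}

A {\it drilling} of a datum is a manifold $\hat X$ with a Riemannian metric $\hat G$ and a function $\hat u$, obtained by changing $(X\setminus S,G,u)$ near $S$. In our construction the new pieces fiber over strata. So any finite collection of controlled tensors, or circle bundles with controlled connection forms, carries over to $\hat X$ by pullback, provided the change is made close enough to $S$.

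A drilling is {\it cusped} if over $K$ it is covered by finitely many regions of the following form. The coordinates are $z$ in a compact ball, $t_j\le0$, and $\vartheta_j\in S^1$, and there is a coframe
\begin{equation}\label{form: coframe}
dz,\qquad dt_j,\qquad e^{t_j}(d\vartheta_j+\alpha_j).
\end{equation}
The $\alpha_j$ are smooth $1$-forms in the variables $z$ and $e^{t_j}\ge0$. The function $\hat u$, the controlled functions, the matrix of $\hat G$, and its inverse are smooth in these variables.

Finally, suppose that a datum $X$ maps locally to data $X_j$, by maps which in charts are
\[
\pi_j(y,x)=\bigl(\pi_j(y),(x_i)_{i\in I_j}\bigr)
\]
for a partition $\{I_j\}$ of the factors. Suppose that the $\pi_j$ respect the connections, and that $G-\sum\pi_j^*G_j$ and $u-\sum\pi_j^*u_j$ are controlled. We call this a {\it sum relation}.

\begin{thm}\label{thm: drill}
Suppose given finitely many data, estimates, and sum relations. Then the data have cusped drillings, made in arbitrarily small neighborhoods of the arrangements, which satisfy the same sum relations. Each estimate holds for the drillings, with ``dominant'' replaced by ``positive definite'' and with its constants changed by an arbitrarily small amount.
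\end{thm}

\begin{proof}
We use induction on the largest rank $k$ of a factor. For $k=0$ there is nothing to do. All parameters below are the same for all the data.

{\bf Step 1: enlarging the list.} For sets $I$ of factors of rank $k$, the local pieces $Y_I$ form immersed arranged manifolds. By Lemma~\ref{lem: estimates}(2), the restricted data on them satisfy the same estimates. Add these data and estimates to the list. For each form $A$ of the original list, also add the estimates of Remark~\ref{rmk: bounds} for the forms $\Omega_i=d\cA_i$ on $Y_I$, $i\in I$.

{\bf Step 2: changing the data.} Since $k$ is maximal, for small $\rho_0$ the sets $\{|x_i|<2\rho_0\}$, with $V_i$ of rank $k$, form bundles with structure group $N_{V_i}$. For each such type choose $\ka_1$ above all the values $\ka_i(y)$. Let $\tilde g_i$ be $\tilde g_{\ka_i(y)}$ with $dx_i$ replaced by $dx_i+\cA_i\xi_i$, and put
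\[
F_i=\bigl(1-\chi(|x_i|/\rho_0)\bigr)F_{\ka_i(y)}(x_i),\qquad
\chi_I=\prod_{i\in I}\bigl(1-\chi(r_i/\e^5)\bigr)\prod_{i\notin I}\chi(r_i/\e^5).
\]
Here $i$ runs over the factors of rank $k$. On $X'=\{r_i>\lambda f(-1)\}$ define
\begin{equation}\label{form: new data}
G'=\sum_I\chi_I\Bigl(G_I+\sum_{i\in I}\tilde g_i\Bigr),\qquad
u'=\sum_I\chi_Iu_I+\sum_iF_i .
\end{equation}
These formulas do not depend on the chart. The metric $G'$ is normal, $u'$ is creased, and $X'$ has only factors of rank less than $k$.

Call $\{\lambda f(-1)<r_i<\lambda f(0)\}$ the $i$th {\it collar}. It projects to the rescaled cone $Z$ of $V_i$, uniquely up to the finite group $N_{V_i}/S^1$. Choose an invariant connection on $Z$. Using a controlled cutoff, change the connection of $X'$ so that on the collar the factors inside $V_i$ get their connection forms from $Z$.

On the intersection of the collars $i\in I$, formula (\ref{form: new data}) is then a sum relation between $X'$, $Y_I'$, and the rescaled cones. Indeed, $r$, $t$, and $\theta+\cA_i$ are controlled there.

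{\bf Step 3: estimates on $X'$.} Let $C_1$ denote constants that depend on the enlarged list and $\rho_0$, but not on $\delta,\eta,b,\e$. The symbol $o(1)$ refers to $\e\to0$.

At a given point let $I=\{i: r_i\le2\e^5\}$. For $j\notin I$ the leading metric is still $g_\ka$, and
\[
F_j=\delta\bigl(1-\chi(|x_j|/\rho_0)\bigr)|x_j|^{1+\e}(1+\psi_\ka\circ\phi_\ka).
\]
By Propositions~\ref{prop: path}(2) and~\ref{prop: plug} and Lemma~\ref{lem: estimates}, its Hessian for the old metric is at least $-C_1\delta A_*$, both on $X$ and on $Y_I$. Also $|F_j|$ and $|dF_j|$ are at most $C_1\delta$. If $I$ is empty, then $G'=G$, and for small $\delta$ this proves the estimates.

Suppose $I$ is nonempty. In the $G'$-norm, $G'$ differs by $o(1)$ from the direct sum of $G_I$ and the metrics $\tilde g_\ka$ of the factors. Hence
\[
|d\gamma|_{G'}=|d\gamma|_{G_I}+o(1),\qquad |du'|_{G'}\le|du_I|+C_1\delta+o(1),
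\]
and likewise for $|u'|$.

Now apply Lemma~\ref{lem: estimates}(3) to $G'-2d\tau^2$ and $\gamma+u'$. By Proposition~\ref{prop: plug}, on the factor $V_i$, $i\in I$, the form $\tilde A_i$ is at least a constant times $\e^{-1/4}A_*$. It therefore absorbs the Hessian of $\sum_J\chi_Ju_J$ along $V_i$, whose $A_*$-norm is bounded independently of $\e$. The form $D=A_I+\sum_{i\in I}\tilde A_i$ is at least $A_*/C_1$, and we obtain
\begin{gather*}
A'\ge\bigl(1-C_1\delta-o(1)\bigr)D,\qquad |du'|_D\le|du_I|_{A_I}+C_1\delta+o(1),\\
\Rm'\le\Rm_I+C\eta\delta^{-2}\sum_{i\in I}\tilde A_i\wedge\tilde A_i+o(1)\,D\wedge D .
\end{gather*}
Choose $\delta$ small, and then $\eta$ with $\eta\delta^{-2}$ small. By superadditivity of $A\wedge A$, every estimate of the enlarged list persists up to a small error, for any $b$ and all small $\e$.

{\bf Step 4: the remaining parameters.} With $\delta$ and $\eta$ fixed, each cone $Z$ is a datum with $K=\{\frac12\le r\le3\}$ and $\tau=r$, independent of $b$ and $\e$. Equip it with the estimates (\ref{form: Z}), and with those of Remark~\ref{rmk: bounds} for $\Omega=d\theta$ near $\{r\le f(0)\}$. These determine a constant $\Lambda$. Choose $b$ as in Lemma~\ref{lem: end}. Finally choose $\e$ small enough for Steps~3 and~5.

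{\bf Step 5: attaching the ends.} Apply the induction hypothesis to the $X'$, the $Y_I'$, and the rescaled cones. Cut the compact sets off inside the collars. Include the given sum relations, those found in Step~2, and the actions of the groups $N_V/S^1$ on the cones.

Let $\hat\cE$ be the end built from $\hat Z$, rescaled. By the sum relations, over the intersection of the collars $i\in I$ the manifold $\hat X'$ is the twisted product of $\hat Y_I'$ with the collar parts of the $\hat\cE_i$. Its function there is $\hat u_I'$ plus the functions $F$ of the ends. Attach the full twisted products of $\hat Y_I'$ with $\prod_{i\in I}\hat\cE_i$, for all $I$. They agree on overlaps for the same reason. This defines $(\hat X,\hat G,\hat u)$.

We check the original estimates on an attached piece. Let $D=\hat A_I'+\sum_{i\in I}A_{\hat\cE_i}$. By Step~1, the tensors built from the $\Omega_i$ in Appendix~\ref{sec: formulas} have $\hat A'_I$-norms bounded independently of $\e$. By Lemma~\ref{lem: end} and rescaling, $|\xi|$, $|F|$, and the $A_{\hat\cE}$-norms of $dF$, $\xi^\flat$, $d\xi^\flat$ are $O(\sqrt\lambda)$. All the constants here were fixed before $\e$. So Appendix~\ref{sec: formulas} gives
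\[
\hat A=D+o(1)D,\qquad
\Rm\le\Rm_{\hat Y_I'}+C\eta\delta^{-2}\sum_{i\in I} A_{\hat\cE_i}\wedge A_{\hat\cE_i}+o(1)\,D\wedge D .
\]
The norms $|d\gamma|$ are those of $\hat Y_I'$. The quantities $|\hat u|$, $|d\hat u|_{\hat G}$, $|d\hat u|_{\hat A}$ exceed those of $\hat Y_I'$ by at most $C\delta+o(1)$. This proves the estimates.

Formula (\ref{form: new data}) and the attaching of ends treat the factors separately, and do not change controlled summands. Hence the sum relations are preserved.

Twisted products of cusped pieces are cusped. A uniformly spacelike level set of a function that is smooth in $z$ and $e^{t_j}$ is also cusped. Indeed, where all $e^{t_j}$ vanish, its differential is a nonzero combination of the $dz$, so the implicit function theorem eliminates one of the variables $z$. Hence $\hat\cE$ and $\hat X$ are cusped.
\end{proof}

\section{Proof of Theorems~\ref{thm: main} and~\ref{thm: proj}}

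Normalize $M$ to have $-4\le\sec\le-1$. Let $Z$ be the set of negative vectors in $\C^{n,1}$, modulo unit scalars and $\pi_1(M)$. Since $S$ has reflection type, orthogonal splittings of $\C^{n,1}$ make $Z$ an arranged manifold.

Let $-\rho^2$ be the Hermitian norm. The metric $d\rho^2+\rho^2g_M$ differs from the flat Hermitian form by products of regular $1$-forms. So it is normal, with all $\ka_i=0$. Choose a controlled homogeneous $r>0$ equal to $\rho$ away from a small neighborhood of $S$. By Lemma~\ref{lem: control}, $M\setminus S$ is isometric to $B\setminus S$, where $B=\{r=1\}$ carries a normal metric of $\sec\le-1$. For Theorem~\ref{thm: proj}, take instead the compact $B$ of Proposition~\ref{prop: path}(3).

In either case, Lemma~\ref{lem: crease} gives an $\eta$-crease on $B$ supported near $S$. Form the Lorentzian cone of Section~\ref{sec: end} with $m=1$ and $\eta$ small. Apply Theorem~\ref{thm: drill} to it and the estimates (\ref{form: Z}). Let
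\[
N=\{\Psi=0\}\subset\hat Z,\qquad \Psi=\hat u-\log r .
\]
Along $N$ we have $\langle d\Psi,d\Psi\rangle=-1+O(\eta)$ and $\Hess\Psi=A>0$. So $N$ is Riemannian, and by (\ref{form: gauss})
\[
\Rm_N\le\left(\eta-\tfrac12\right)A\wedge A<0
\]
on every plane. Away from the chosen neighborhood of $S$, the hypersurface is $\{r=1\}$ with its original metric.

The rest of $N$ is cusped. The form of the coframe (\ref{form: coframe}) shows that $N$ is complete and has finite volume. The structure functions of the dual frame are smooth in $z$ and $e^{t_j}\ge 0$, and the frame preserves this class of bounded functions. By Koszul's formula all components of all covariant derivatives of the curvature lie in the class. So $N$ is $A$-regular.

It remains to identify $N$. Replace $\hat u$ by $s\hat u$ in the equation of $N$, and let $s$ decrease from $1$ to $0$. Then do the same in the equations of the ends, in order of decreasing rank. By (\ref{form: Z}), each hypersurface stays uniformly spacelike while it moves. It is therefore transverse to the faces $e^{t_j}=0$, and the diffeomorphism type does not change. We arrive at the complement in $B$ of the closed tubes $\{r_i\le\lambda\}$, with one value of $\lambda$ for each rank. Shrinking the tubes radially, lowest rank first, identifies this complement with $B\setminus S$. \qed

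\section{Proof of Corollary~\ref{cor: main}}

Part (1) follows from the Cartan-Hadamard theorem. Part (2) is the theorem of Farrell-Jones \cite[Addendum 0.5]{FJ} on complete $A$-regular manifolds of nonpositive curvature.

For (3), Ballmann proved that the fundamental group of a finite volume rank one manifold contains a rank one isometry. By results of Sisto and Osin, such a group is virtually cyclic or acylindrically hyperbolic; see \cite{Bel-survey} for both statements. Our group surjects onto $\pi_1(M)$, so it is not virtually cyclic. \qed

\appendix

\section{Product charts}

Local product decompositions are proved in \cite{CHL,dBP}. We include a proof because we need equivariance and smooth dependence on $\ka$, including at $\ka=0$.

\begin{lem}\label{lem: product}
Let $p\in V$, and let $\ka\ge0$ range over a compact interval on which all $\ka c_{V_i}<1$. Near $p$ there is a $W_p$-equivariant biholomorphism, smooth in $\ka$ and tangent to the identity at $p$, that takes $\nabla$ to the product connection $\nabla'$ of \textup{(\ref{form: split})}.
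\end{lem}

\begin{proof}
Center the linear coordinate $z$ at $p$, and let $e$ be its Euler field. We have $\nabla=\nabla'-\ka R$, with $R$ holomorphic, and $\nabla'_e=e-\ka\Pi$, where $\Pi=\sum_{H\ni p}\pi_H$. The eigenvalues of $\ka\Pi$ and of $\ka\,\mathrm{ad}\,\Pi$ are less than $1$. So the equation
\[
eP-\ka[\Pi,P]=\ka R(e)P,\qquad P(0)=\mathrm{id},
\]
has a unique power series solution, which converges by the usual majorant argument.

The meromorphic $1$-form $B=P^{-1}\nabla P-\nabla'$ satisfies $B(e)=0$, and its homogeneous components have degree at least $1$. Flatness gives $L_eB=\ka[\Pi,B]$, so $B=0$.

As $\nabla$ is torsion-free, $P^{-1}dz$ is $\nabla'$-closed. By Cartan's formula it equals $\nabla's_1$, where $s_1=(e-\ka\Pi)^{-1}(P^{-1}z)$. Likewise $dz=\nabla's_0$, where $s_0=(1-\ka\Pi)^{-1}z$.

Put $s_t=(1-t)s_0+ts_1$. In a $\nabla'$-parallel frame, the components of $s_0$ and $s_1$ are affine coordinates for $\nabla'$ and $\nabla$, respectively. The flow of the holomorphic field $(\nabla's_t)^{-1}(s_0-s_1)$ keeps the components of $s_t$ constant. It is equivariant, so it preserves the mirrors. The inverse of its time one map is the required biholomorphism.
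\end{proof}

\section{The heat equation near mirrors}\label{sec: heat}

A Dunkl cone is polyhedral with cone angles at most $2\pi$, so it is an Alexandrov space of nonnegative curvature. Its heat kernel has Gaussian bounds, and nonnegative weak subsolutions are locally bounded in terms of their $L^2$-norms \cite{KMS,Stu}. The mirrors have zero capacity. Hence a bounded solution off the mirrors, with values in a flat unitary bundle, has locally square integrable gradient, and its norm is a weak subsolution across them.

\begin{lem}\label{lem: heat}
Let $u$ be a bounded $W_p$-invariant solution of $\p_tu=\Delta u$, defined off the mirrors near $(p,t_0)$. Then $\p_t^N\p^i\bar\p^ju$ is bounded near $(p,t_0)$, for all $N$ and all $i,j\le2$.
\end{lem}

\begin{proof}
Energy estimates and difference quotients bound all derivatives of $u$ in $t$ and along the Euclidean factor of a product chart. So it suffices to treat $N=0$.

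First consider a generic mirror point. With the other variables fixed, $u$ and these derivatives descend to a two-dimensional cone of angle $2\pi/\beta$, where $\beta\ge2$ by invariance under the reflection. Let $w$ be its flat coordinate. By the equation, $(\p_w\bar\p_w)^ju$ is bounded for every $j$.

Separation of variables therefore writes $u$ as a bounded harmonic function, plus a multiple of $|w|^2$, plus a remainder $O(|w|^3)$ with the corresponding bounds on two derivatives. Bounded harmonic functions are series in $w^\beta$ and $\bar w^\beta$. So the first two derivatives of $u$ are bounded. The same applies to $\p_w\bar\p_wu$ and to tangential derivatives, which proves the lemma at such points.

In general we use induction on $i+j$. The tensor $U=\p^i\bar\p^ju$ is locally square integrable, being part of the gradient of a bounded solution. Consider a stratum $Y$ of real codimension at least $4$. By a second induction, on the codimension, $v=|U|$ is a locally bounded weak subsolution off $Y$.

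Let $\Theta$ be the $C^1$ convex function equal to $v^2$ for $v\le\nu$ and linear beyond. Test the differential inequality for $\Theta(v)$ against a fixed cutoff multiplied by $\chi(\rho/\e)$, where $\rho$ is the distance to $Y$ and $\chi$ is as in Section~\ref{sec: end}. The functions $\Delta\chi(\rho/\e)$ are bounded in $L^2$ and have shrinking supports, while $\Theta(v)\le2\nu v\in L^2$. So their contribution vanishes as $\e\to0$.

Letting $\nu\to\infty$ now bounds $\int|\nabla v|^2$ locally by $\int v^2$. Hence $v$ is a weak subsolution across $Y$, and is locally bounded.
\end{proof}

\section{Curvature formulas}\label{sec: formulas}

The following are standard; see \cite[Chapters 1 and 9]{Besse}.

{\bf Hypersurfaces.} On a nondegenerate level set $N$ of a function $\Psi$,
\begin{equation}\label{form: gauss}
\begin{gathered}
\Rm_N=\Rm+\frac{\Hess\Psi\wedge\Hess\Psi}{\langle d\Psi,d\Psi\rangle},\\
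\Hess_NF=\Hess F-\frac{\langle dF,d\Psi\rangle}{\langle d\Psi,d\Psi\rangle}\Hess\Psi .
\end{gathered}
\end{equation}

{\bf Cones with varying link.} Consider $dr^2+r^2\s$, where $\s$ depends on $r$. Let a prime denote the derivative along $e=r\p_r$, and let $X,Y$ be tangent to the link. Then
\begin{equation}\label{form: cone curv}
\begin{gathered}
r^{-2}\Rm(e,X)=-\tfrac12(\s'+\s'')(X,X)+\tfrac14|\s'(X,\cdot)|_\s^2,\\
r^{-2}\Rm(X,Y)=\bigl(\Rm_\s-(\s+\tfrac12\s')\wedge(\s+\tfrac12\s')\bigr)(X,Y).
\end{gathered}
\end{equation}
The components with exactly one entry $e$ are $r^2$ times linear expressions in $\nabla^\s\s'$. For a function $F$,
\begin{equation}\label{form: cone hess}
\begin{gathered}
\Hess F(e,e)=F''-F',\\
\Hess F(e,X)=X(F'-F)-\tfrac12\s'(X,\nabla^\s F),\\
\Hess F(X,Y)=\bigl(\Hess_\s F+F'(\s+\tfrac12\s')\bigr)(X,Y).
\end{gathered}
\end{equation}

{\bf Twisted products.} Let $Y$ be pseudo-Riemannian, and let $\cE_i$ be Riemannian manifolds with Killing fields $\xi_i$. A {\it twisted product} is locally the product $Y\times\prod\cE_i$, with $dx_i$ replaced by $dx_i+\cA_i\xi_i$ in the metric, where the $\cA_i$ are $1$-forms on $Y$. It is a submersion with totally geodesic fibers.

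Put $\Omega_i=d\cA_i$, and split vectors into horizontal and vertical parts. By O'Neill's formulas, the curvature tensor differs from the sum of those of $Y$ and the $\cE_i$ by a universal linear combination, with permuted entries, of
\[
|\xi_i|^2\,\Omega_i\otimes\Omega_i,\qquad \nabla\Omega_i\otimes\xi_i^\flat,\qquad \Omega_i\otimes d\xi_i^\flat,\qquad (\Omega_i\cdot\Omega_j)\otimes\xi_i^\flat\otimes\xi_j^\flat .
\]
An invariant function on $\cE_i$ keeps its Hessian. The Hessian of a function $F$ on $Y$ changes by multiples of the symmetrized products $(\Omega_i\cdot dF)\otimes\xi_i^\flat$.

\end{document}
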